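\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\rn}{\mathrm{RN}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\AGL}{\mathrm{AGL}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dfn}[1]{\textit{\textbf{#1}}}
\numberwithin{equation}{section}

\begin{document}
\title[Reconstruction numbers of affine groups]{On the reconstruction numbers of affine groups\\ in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ act on a set $\Omega$. The $k$-deck of a finite subset $X$ of $\Omega$ lists, with multiplicity, the $G$-orbits of the subsets of $X$ of size at most $k$. Pebody, Radcliffe and Scott showed that a finite subset of the plane is determined up to rigid motion by its $18$-deck, and conjectured that a bound of this kind exists in every dimension. We prove their conjecture. More generally, for each $d$ there is an integer $k$ such that, for every field $K$ of characteristic zero and every subgroup $G$ of $\AGL_d(K)$, each finite multiset in $K^d$ is determined up to the action of $G$ by its $k$-deck.
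\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group acting on a set $\Omega$. Informally, the \dfn{reconstruction number} of this action is the least $k$ such that a finite subset of $\Omega$ can be recovered, up to the action of $G$, from an unlabelled list of its subsets of size at most $k$, each of which is itself known only up to the action of $G$. This framework, which grew out of the reconstruction conjectures for graphs, was set up by Alon, Caro, Krasikov and Roditty~\cite{ACKR}. Its basic geometric instance is the question \emph{``how large must $k$ be if the shapes of the $k$-point subsets of a finite set in $\mathbb{R}^d$ are to determine the shape of the whole set?''}

We need some definitions. A \dfn{multiset} on $\Omega$ is a finitely supported function $f:\Omega\to\{0,1,2,\dots\}$, and we identify a finite set with its indicator function. Multisets $f$ and $f'$ are \dfn{equivalent} if $f'=f\circ g$ for some $g\in G$. For a tuple $I=(y_1,\dots,y_r)\in\Omega^r$, put
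$$
f(I)=f(y_1)\cdots f(y_r),\qquad D_f(I)=\sum_{J\in GI}f(J),
$$
where $GI$ is the orbit of $I$. We write $f\sim_k f'$, and say that $f$ and $f'$ have the same \dfn{$k$-deck}, if $D_f(I)=D_{f'}(I)$ for all tuples $I$ of length at most $k$. A tuple of length at most $k$ uses at most $k$ members of the multiset, so these numbers are determined by the list of orbits of submultisets of size at most $k$. The reconstruction number $\rn(G,\Omega)$ is the least integer $k\geq 2$ such that
$$
f\sim_k f' \hbox{ implies that $f$ and $f'$ are equivalent},
$$
or $\infty$ if there is no such integer. For the action of $G$ on itself by left multiplication we write $\rn(G)$.

The counting method of~\cite{ACKR} recovers a set of $n$ points of $\mathbb{R}^d$ up to isometry from a deck of order $O_d(\log n)$. Bounds independent of $n$ are harder to find. Radcliffe and Scott~\cite{RS1} showed that the $3$-deck determines a finite subset of $\mathbb{R}$ up to translation. For finite cyclic groups the $6$-deck suffices~\cite{GM,Pebody}, and Pebody~\cite{Pebody} treated all finite abelian groups. In 2003, Pebody, Radcliffe and Scott~\cite{PRS} proved that the $18$-deck determines a finite subset of the plane up to rigid motion. They conjectured that in every dimension $d$ some bound depending only on $d$ will do. Their proof uses the fact that the rotation group of the plane is abelian, and we know of no earlier bound independent of $n$ for any $d\geq 3$. We prove the conjecture here.

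\subsection{Main results}
Our first result applies to all groups of affine transformations.

\begin{theorem}\label{t:affine}
For every positive integer $d$ there is an integer $k(d)$ with the following property. If $K$ is a field of characteristic zero and $G\leq\AGL_d(K)$, then
$$
\rn(G,K^d)\leq k(d).
$$
In particular, every finite multiset in $\mathbb{R}^d$ is determined up to isometry by its $k(d)$-deck.
\end{theorem}

Thus the same conclusion holds for orientation-preserving isometries and for similarities. It also holds for spheres and real hyperbolic spaces, which are orbits of linear groups. We deduce Theorem~\ref{t:affine} from a statement about regular actions.

\begin{theorem}\label{t:linear}
For every positive integer $n$ there is an integer $R(n)$ such that $\rn(\Gamma)\leq R(n)$ whenever $\Gamma\leq\GL_n(K)$ and $K$ is a field of characteristic zero.
\end{theorem}

The \emph{labelled} problem is treated by del Valle, Gill and Spiga~\cite{dVGS}. There one is told which subtuple of one configuration corresponds to which subtuple of the other, and the resulting invariant is the relational complexity. They bound it by $d+2$ for all subgroups of $\AGL_d(q)$ at once. The idea is that a chain condition limits the number of points needed to pin down a group element. Two locally equivalent configurations can therefore be made to agree on a frame, after which each remaining point is compared with that frame. Our argument has a similar outline, although we use no theorem from~\cite{dVGS}.

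Without labels, a frame $F$ in a set $X$ no longer pins down anything, because $X$ may contain a great many copies of $F$. The ambiguity is measured by
$$
H_F(X)=\{g\in G\mid gF\subseteq X\}.
$$
Our central result says that boundedly many points always confine this ambiguity to a group that is almost abelian. In it, $\GL_n(\Qb)$ acts on itself by left multiplication.

\begin{theorem}\label{t:pin}
For every positive integer $n$ there is an integer $m(n)$ with the following property. Every non-empty finite subset $X$ of $\GL_n(\Qb)$ has a non-empty subset $F$ of size at most $m(n)$ such that $H_F(X)$ lies in a subgroup of $\GL_n(\Qb)$ having a diagonalizable subgroup of index at most $m(n)$.
\end{theorem}

The one deep result used in the proof is Breuillard's height gap theorem~\cite{Breuillard}. Part of the argument is by compactness, so we obtain no explicit value for $k(d)$. In Proposition~\ref{p:examples} we show that $k(d)\geq d+1$ and that the assumption on the characteristic cannot be dropped.

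\subsection{Structure of the paper}
Section~\ref{s:frames} explains how to compare two multisets on a frame, and deals with groups that are diagonalizable up to finite index. Section~\ref{s:heights} contains the arithmetic argument needed for semisimple groups. We prove Theorem~\ref{t:pin} in Section~\ref{s:pin}, and Theorems~\ref{t:affine} and~\ref{t:linear} in Section~\ref{s:proofs}. The examples are in Section~\ref{s:examples}.

\section{Frames and decks}\label{s:frames}

Throughout this section $G$ acts on $\Omega$. Note that $f\sim_1f'$ implies $\sum_y f(y)=\sum_y f'(y)$. In particular, the zero multiset is determined by its $1$-deck, and we ignore it from now on.

\subsection{Comparing two multisets on a frame}
We call a non-empty tuple a \dfn{frame} if its pointwise stabilizer in $G$ is trivial. If the entries of a tuple $I$ include those of a frame, then
\begin{equation}\label{e:sum}
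D_f(I)=\sum_{g\in G}f(gI).
\end{equation}

\begin{lemma}\label{l:frame}
Let $f$ and $f'$ be multisets on $\Omega$, and let $P$ be a frame consisting of $\ell$ points of $\supp f$. Suppose that $H_P(\supp f)$ is contained in a subgroup $Z$ of $G$ with $\rn(Z)\leq r$. If $f\sim_{r(\ell+1)}f'$, then $f$ and $f'$ are equivalent.
\end{lemma}

\begin{proof}
Put $u(g)=f(gP)$ and $u'(g)=f'(gP)$. These functions on $G$ are finitely supported because $P$ is a frame, and $\supp u\subseteq Z$. Since $D_{f'}(P)=D_f(P)>0$, we may replace $f'$ by an equivalent multiset and assume that $u'(1)>0$. If $u'(z)>0$, then~\eqref{e:sum}, applied to the concatenation of $P$ and $zP$, gives
$$
\sum_{g\in G}u(g)u(gz)=\sum_{g\in G}u'(g)u'(gz)>0.
$$
Hence $g,gz\in Z$ for some $g$, and so $z\in Z$. Thus $\supp u'\subseteq Z$.

For $y\in\Omega$, define multisets on $Z$ by $u_y(g)=u(g)f(gy)$ and $u'_y(g)=u'(g)f'(gy)$. Both vanish identically unless $y$ lies in a certain finite set $\{y_1,\dots,y_t\}$. Choose an integer $B$ larger than all their values, and set
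$$
\varphi=\sum_{i=1}^tB^iu_{y_i},\qquad \varphi'=\sum_{i=1}^tB^iu'_{y_i}.
$$
Let $q\leq r$ and $z_1,\dots,z_q\in Z$. Expanding the product and using~\eqref{e:sum}, we get
$$
\sum_{g\in Z}\varphi(gz_1)\cdots\varphi(gz_q)=\sum_{i_1,\dots,i_q}B^{i_1+\dots+i_q}\,D_f(z_1P,z_1y_{i_1},\dots,z_qP,z_qy_{i_q}),
$$
and likewise for $\varphi'$ and $f'$. The tuples on the right have length $q(\ell+1)$, so $\varphi\sim_r\varphi'$ in the regular action of $Z$. Therefore there is $z\in Z$ with $\varphi'(g)=\varphi(zg)$ for all $g\in Z$. Taking $g=1$ and comparing digits in base $B$, we find that
$$
u'(1)f'(y)=u(z)f(zy)\qquad\hbox{for all }y\in\Omega.
$$
Summing over $y$ gives $u(z)=u'(1)>0$, and so $f'=f\circ z$.
\end{proof}

\subsection{Subgroups of finite index}
Arguments of the following type go back to~\cite{PRS,RS2}.

\begin{lemma}\label{l:index}
If $T$ is a subgroup of index $m$ in $G$, then $\rn(G,\Omega)\leq m\,\rn(T,\Omega)$.
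\end{lemma}

\begin{proof}
We may assume that $r=\rn(T,\Omega)$ is finite. Suppose that $f\sim_{mr}f'$ for $G$. Let $g_1=1,g_2,\dots,g_m$ represent the left cosets of $T$, and write $D^T$ for decks with respect to $T$. Choose a finite rational linear combination
$$
\Lambda(\varphi)=\sum_I a_ID^T_\varphi(I),
$$
over tuples of length at most $r$, that takes different values on any two of the multisets $f\circ g_i$, $f'\circ g_j$ having different $r$-decks for $T$.

For $1\leq\ell\leq m$, the function $\Lambda(\varphi)^\ell$ is a linear combination of sums $\sum_{J\in O}\varphi(J)$, where $O$ is a $T$-invariant set of tuples of length at most $mr$. Now
$$
\sum_{i=1}^m\sum_{J\in O}f(g_iJ)=\sum_J w(J)f(J),\qquad\hbox{where }w=\sum_{i=1}^m1_{g_iO}.
$$
The weight $w$ is $G$-invariant, so this expression is unchanged when $f$ is replaced by $f'$. Hence the numbers $\Lambda(f\circ g_i)$ and the numbers $\Lambda(f'\circ g_i)$ have the same first $m$ power sums. By Newton's identities, $\Lambda(f')=\Lambda(f\circ g_i)$ for some $i$. Then $f'$ and $f\circ g_i$ have the same $r$-deck for $T$, and so they are equivalent under $T$.
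\end{proof}

\subsection{Diagonalizable groups}
Sharper forms of the next lemma are known~\cite{GM,Pebody}, and we give a short proof of what we need. The step involving relations with $n+1$ terms is familiar from invariant theory; see~\cite{Domokos}.

\begin{lemma}\label{l:abelian}
If $A$ is a finite abelian group generated by $n\geq1$ elements, then $\rn(A)\leq 3n+6$.
\end{lemma}

\begin{proof}
Put $k=3n+6$ and suppose that $f\sim_kf'$. Write the character group $\widehat A$ additively, and let $\hat f(\chi)=\sum_af(a)\chi(a)$. If $\chi_1+\dots+\chi_r=0$, then $\chi_1(a_1)\cdots\chi_r(a_r)$ depends only on the orbit of $(a_1,\dots,a_r)$. So for $r\leq k$ we have $\prod_i\hat f(\chi_i)=\prod_i\hat f'(\chi_i)$. The case $r=2$ shows that $|\hat f|=|\hat f'|$. Let $S$ be the common support of $\hat f$ and $\hat f'$, and put $\theta=\hat f'/\hat f$ on $S$. Then $S=-S$, $\theta(-\chi)=\theta(\chi)^{-1}$, and
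\begin{equation}\label{e:theta}
\theta(\chi_1)\cdots\theta(\chi_r)=1\quad\hbox{whenever }\chi_i\in S,\ \ \chi_1+\dots+\chi_r=0\ \hbox{ and }\ r\leq k.
\end{equation}

Since $f$ is rational-valued, the numbers $\hat f(\chi)$ and $\hat f(\chi')$ are Galois conjugate whenever $\langle\chi\rangle=\langle\chi'\rangle$. Thus $S$ is the set of all generators of certain cyclic subgroups $C_1,\dots,C_\ell$ of $\widehat A$. In a cyclic group of odd prime power order, each element is both a sum of two generators and a sum of three. In a cyclic $2$-group it is one or the other. Hence each $c\in C_j$ is a sum of two or three generators of $C_j$, and we let $\theta_j(c)$ be the product of the values of $\theta$ on the summands. As $k\geq9$, it follows from~\eqref{e:theta} that $\theta_j$ is a well-defined homomorphism agreeing with $\theta$ on the generators of $C_j$. Together, the $\theta_j$ give a character $\Theta$ of $C=C_1\oplus\dots\oplus C_\ell$.

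Let $C_0$ be the kernel of the summation map $C\to\widehat A$. We claim that $C_0$ is generated by elements with at most $n+1$ non-zero coordinates. Fix a prime $p$. The subgroup generated by the $p$-parts of the $C_j$ is an abelian $p$-group of rank at most $n$. By Burnside's basis theorem, it is generated by the $p$-parts of the $C_j$ with $j$ in some set $J$ of size at most $n$. Given a $p$-element of $C_0$, we can therefore clear each coordinate $j\notin J$ by subtracting a $p$-element of $C_0$ supported on $J\cup\{j\}$. What remains is supported on $J$, and the claim follows.

Since $k\geq 3(n+1)$, the claim and~\eqref{e:theta} show that $\Theta$ is trivial on $C_0$. So $\theta$ extends to a character of $\widehat A$. That is, there is $a\in A$ with $\hat f'(\chi)=\chi(a)\hat f(\chi)$ for all $\chi$, and $f'$ is a translate of $f$.
\end{proof}

\begin{proposition}\label{p:toral}
If $Z\leq\GL_n(\Qb)$ has a diagonalizable subgroup $T$ of index at most $m$, then $\rn(Z)\leq 18m(n+2)$.
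\end{proposition}

\begin{proof}
Let $T_0$ be the torsion subgroup of $T$. Any two multisets on $T_0$ are supported in a finite subgroup, which is generated by $n$ elements. Tuples from this subgroup lie in the same $T_0$-orbit only if they lie in the same orbit of the subgroup. So $\rn(T_0)\leq 3(n+2)$ by Lemma~\ref{l:abelian}.

The torsion-free abelian group $T/T_0$ has a translation-invariant total order. Given a multiset $f$ on $T$, let $P$ consist of two points of $\supp f$ whose images in $T/T_0$ are least and greatest. Then $H_P(\supp f)\subseteq T_0$, and Lemma~\ref{l:frame} gives $\rn(T)\leq 9(n+2)$.

In the action of $T$ on $Z$ by left multiplication, any single point is a frame. Thus $\rn(T,Z)\leq 2\,\rn(T)$, again by Lemma~\ref{l:frame}. Now apply Lemma~\ref{l:index}.
\end{proof}

\section{Finite sets of matrices and their heights}\label{s:heights}

Fix an integer $N\geq2$. We use the following theorem of Mal'cev and Platonov; see~\cite{Wehrfritz} or~\cite[Appendix~B]{BGT}. Every virtually solvable subgroup of $\GL_N(\mathbb{C})$ has a triangularizable normal subgroup of index bounded in terms of $N$. Consequently there is a positive integer $M=M(N)$ such that $\tr[g^M,g'^M]=N$ whenever $g$ and $g'$ generate a virtually solvable subgroup of $\GL_N(\mathbb{C})$.

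We say that a set of invertible $N\times N$ matrices over a field is \dfn{rich} if both of the following hold:
\begin{enumerate}
\item[(R1)] it contains $N^3$ matrices, any $N^2$ of which are linearly independent;
\item[(R2)] it contains matrices $g$ and $g'$ with $\tr[g^M,g'^M]\neq N$.
\end{enumerate}
The goal of this section is the following.

\begin{proposition}\label{p:rich}
There is an integer $\kappa=\kappa(N)$ such that every non-empty finite subset $X$ of $\SL_N(\Qb)$ has a non-empty subset $F$ of size at most $\kappa$ for which $H_F(X)$ is not rich.
\end{proposition}

We shall attach to $X$ numbers $r_j$ that measure how well $j$ points of $X$ can pin down a base point. Non-positive curvature forces $r_j$ to decrease as $j$ grows. Richness, on the other hand, forces $N^3$ points to do almost as well as any larger number.

\subsection{Norms and heights}
Let $L$ be a number field containing the entries of the matrices in $X$. For a place $v$ of $L$, let $|\cdot|_v$ extend the usual absolute value on $\mathbb{Q}_v$, and put $w_v=[L_v:\mathbb{Q}_v]/[L:\mathbb{Q}]$. The weights of the archimedean places sum to $1$, and the product formula says that $\sum_vw_v\log|a|_v=0$ for all $a\in L^\ast$.

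If $v$ is archimedean, we embed $L_v$ in $\mathbb{C}$ and let $\mathcal{B}_v$ be the set of Hermitian norms on $\mathbb{C}^N$. Otherwise $\mathcal{B}_v$ is the set of ultrametric norms on $L_v^N$. In this second case a basis $e_1,\dots,e_N$ is \dfn{orthogonal} for $\beta\in\mathcal{B}_v$ if $\beta(\sum_i\xi_ie_i)=\max_i|\xi_i|_v\beta(e_i)$ for all scalars $\xi_i$. Matrices act by $g\beta=\beta\circ g^{-1}$. We let $o_v$ be the standard Hermitian norm or the standard sup norm.

We need the following standard facts; see~\cite[Chapter~II.10]{BH} for the archimedean case and~\cite{GI,Parreau} for the other. Any two norms $\alpha,\beta\in\mathcal{B}_v$ have a common orthogonal basis $e_1,\dots,e_N$. The formula
$$
d_v(\alpha,\beta)^2=\sum_{i=1}^N\Bigl(\log\frac{\alpha(e_i)}{\beta(e_i)}\Bigr)^2
$$
defines an invariant CAT(0) metric on $\mathcal{B}_v$. In particular, midpoints exist and are unique, and the midpoint $m$ of $y$ and $z$ satisfies
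\begin{equation}\label{e:CN}
d_v(q,m)^2\leq\tfrac12d_v(q,y)^2+\tfrac12d_v(q,z)^2-\tfrac14d_v(y,z)^2\qquad\hbox{for all }q\in\mathcal{B}_v.
\end{equation}

Write $\|g\|_\beta$ for the operator norm of $g$ with respect to $\beta$. For $g\in\SL_N(L)$, take a basis orthogonal for both $\beta$ and $\beta\circ g$, and put $\lambda_i=\log(\beta(ge_i)/\beta(e_i))$. Then
$$
\sum_i\lambda_i=\log|\det g|_v=0,\qquad \log\|g\|_\beta=\max_i\lambda_i,\qquad \log\|g^{-1}\|_\beta=-\min_i\lambda_i.
$$
It follows that
\begin{equation}\label{e:norms}
\|g\|_\beta\geq1,\qquad \|g^{-1}\|_\beta\leq\|g\|_\beta^{N-1},\qquad \log\|g\|_\beta\leq d_v(\beta,g\beta)\leq N\log\|g\|_\beta.
\end{equation}

A \dfn{base point} is a family $b=(b_v)$ with $b_v\in\mathcal{B}_v$ for all $v$ and $b_v=o_v$ for all but finitely many $v$. The group $\SL_N(L)$ acts on base points, and two base points have a midpoint, taken place by place. Put
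$$
d(b,b')=\sum_vw_vd_v(b_v,b'_v),\qquad h_b(g)=\sum_vw_v\log\|g\|_{b_v}.
$$
All such sums have only finitely many non-zero terms. By~\eqref{e:norms},
\begin{equation}\label{e:compare}
0\leq h_b(g)\leq d(b,gb)\leq Nh_b(g)\qquad\hbox{for all }g\in\SL_N(L).
\end{equation}

For the rest of this section we abbreviate $H_F(X)$ to $H_F$. If $F$ is non-empty, this is a finite subset of $\SL_N(L)$. For $j\geq1$, define
$$
r_j=\min_{\substack{F\subseteq X\\ 1\leq|F|\leq j}}\ \inf_b\ \max_{g\in H_F}h_b(g).
$$
The sequence $(r_j)$ is non-increasing.

For a finite subset $S$ of $\SL_N(L)$, let
$$
\hat h(S)=\lim_{t\to\infty}\frac1t\sum_vw_v\log\max_{g\in S^t}\|g\|_{o_v}.
$$
The height gap theorem~\cite{Breuillard} provides a constant $\varepsilon=\varepsilon(N)>0$, independent of $L$, such that $\hat h(S)\geq\varepsilon$ whenever $1\in S=S^{-1}$ and $\langle S\rangle$ is not virtually solvable.

\begin{lemma}\label{l:gap}
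If $H_F$ is rich for every non-empty $F\subseteq X$ with $|F|\leq j$, then $r_j\geq\varepsilon/(2N)$.
\end{lemma}

\begin{proof}
Take such an $F$, a base point $b$, and $g,g'\in H_F$ as in (R2). The set $S=\{1,g^{\pm1},g'^{\pm1}\}$ generates a group that is not virtually solvable. The operator norms for $o_v$ and $b_v$ differ by a bounded factor, which is $1$ for almost all $v$. Hence, by~\eqref{e:norms},
$$
\varepsilon\leq\hat h(S)\leq\sum_vw_v\log\max_{x\in S}\|x\|_{b_v}\leq N\bigl(h_b(g)+h_b(g')\bigr).
$$
So one of $h_b(g)$ and $h_b(g')$ is at least $\varepsilon/(2N)$.
\end{proof}

\subsection{More points do much better}
Square-root growth of displacement under repeated doubling is a known feature of CAT(0) spaces; see Breuillard and Fujiwara~\cite{BF}. Since we must add the contributions of all places, we need a version for first moments. It is an analogue of Khintchine's inequality.

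\begin{lemma}\label{l:khintchine}
Let $\ell_0,\dots,\ell_{J-1}\geq0$, and let $p_J,p_{J-1},\dots,p_0$ be random points of $\mathcal{B}_v$, generated in this order with $p_J$ fixed. Suppose that at step $i$ the earlier choices determine two points at distance $\ell_i$ with midpoint $p_{i+1}$, and that $p_i$ is chosen from these two by a fair coin. Then, for every $q\in\mathcal{B}_v$,
$$
\mathbb{E}\,d_v(q,p_0)\geq\frac1{12}\bigl(\ell_0^2+\dots+\ell_{J-1}^2\bigr)^{1/2}.
$$
\end{lemma}

\begin{proof}
Put $\sigma=(\sum_i\ell_i^2)^{1/2}$, which we may assume is positive, and let $\psi(p)=(d_v(q,p)^2+\sigma^2)^{1/2}$. Take points $y$ and $z$ at distance $\ell$ with midpoint $m$. Write $a=d_v(q,y)$, $a'=d_v(q,z)$ and $S=\frac12(\psi(y)+\psi(z))$. By~\eqref{e:CN},
$$
\psi(m)^2\leq S^2+\tfrac14(\psi(y)-\psi(z))^2-\tfrac14\ell^2.
$$
Moreover
$$
|\psi(y)-\psi(z)|=\frac{|a^2-a'^2|}{2S}\leq\frac{\ell(a+a')}{2S}\qquad\hbox{and}\qquad(a+a')^2+4\sigma^2\leq4S^2,
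$$
the last by the triangle inequality in $\mathbb{R}^2$. Thus $S^2-\psi(m)^2\geq\ell^2\sigma^2/(4S^2)$, and so
$$
S-\psi(m)\geq\frac{\ell^2\sigma^2}{8S^3}.
$$
Let $\mu_i=\mathbb{E}\,\psi(p_i)$. We apply the last inequality at step $i$ and take expectations, noting that the expectation of $S$ is $\mu_i$. By Jensen's inequality,
$$
\mu_i-\mu_{i+1}\geq\frac{\ell_i^2\sigma^2}{8\mu_i^3}.
$$
In particular $\mu_0\geq\mu_1\geq\dots\geq\mu_J\geq\sigma$, and summing over $i$ yields $\mu_0-\sigma\geq\sigma^4/(8\mu_0^3)$. If $\mu_0<13\sigma/12$, then the left-hand side is less than $\sigma/12$ and the right-hand side is greater than $\sigma/12$. Therefore $\mu_0\geq13\sigma/12$. The result follows, because $\psi(p)\leq d_v(q,p)+\sigma$.
\end{proof}

\begin{lemma}\label{l:decay}
For all positive integers $j$ and $J$, we have
$$
r_j\geq\frac{\sqrt J}{12N}\,r_{2^Jj}.
$$
\end{lemma}

\begin{proof}
Let $\eta>0$. Choose a non-empty $F\subseteq X$ with $|F|\leq j$, and a base point $b$, such that $h_b(g)\leq r_j+\eta$ for all $g\in H_F$. We construct sets $E_i\subseteq H_F$ with $|E_i|\leq2^i$ and base points $b^i$, for $0\leq i\leq J$, starting from $E_0=\{1\}$ and $b^0=b$.

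Suppose that $E_i$ and $b^i$ are given, with $i<J$. The set $E_iF$ is contained in $X$ and has size at most $2^Jj$. So there is $c_i\in H_{E_iF}$ with $h_{b^i}(c_i)\geq r_{2^Jj}$. Put $E_{i+1}=E_i\cup c_iE_i$, which is contained in $H_F$, and let $b^{i+1}$ be the midpoint of $b^i$ and $c_ib^i$.

Choose $\epsilon_{J-1},\dots,\epsilon_0\in\{0,1\}$ independently and uniformly. Put $p_J=b^J$ and
$$
p_i=c_{J-1}^{\epsilon_{J-1}}\cdots c_i^{\epsilon_i}\,b^i\qquad(0\leq i<J).
$$
Given $\epsilon_{J-1},\dots,\epsilon_{i+1}$, the two possible values of $p_i$ have midpoint $p_{i+1}$. At the place $v$ they are at distance $\ell_{i,v}=d_v(b^i_v,c_ib^i_v)$. By Lemma~\ref{l:khintchine}, the Cauchy--Schwarz inequality and~\eqref{e:compare},
$$
\mathbb{E}\,d(b,p_0)\geq\frac1{12}\sum_vw_v\Bigl(\sum_i\ell_{i,v}^2\Bigr)^{1/2}\geq\frac1{12\sqrt J}\sum_{i=0}^{J-1}d(b^i,c_ib^i)\geq\frac{\sqrt J}{12}\,r_{2^Jj}.
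$$
On the other hand, $p_0=eb$ for some $e\in E_J\subseteq H_F$, and so $d(b,p_0)\leq N(r_j+\eta)$. Now let $\eta$ tend to $0$.
\end{proof}

\subsection{More points do not do much better}
In the next lemma we avoid cancellation in a product of two matrices by inserting one of boundedly many others. This device is familiar from the work of Abels, Margulis and Soifer~\cite{AMS}. Here it has to work at all places at once. From now on, $s=N^3$.

\begin{lemma}\label{l:nodecay}
There is a constant $C=C(N)$ with the following property. If $H_F$ is rich for every non-empty $F\subseteq X$ with $|F|\leq j+1$, then $r_s\leq C(r_j+1)$.
\end{lemma}

\begin{proof}
Let $\rho>r_j$. Choose a non-empty $F_0\subseteq X$ with $|F_0|\leq j$, and a base point $b$, such that $h_b(g)\leq\rho$ for all $g\in H_{F_0}$. Let $x\in X$ have $h_b(x)$ as large as possible. By (R1) there are $c_1,\dots,c_s\in H_{F_0\cup\{x\}}$, any $N^2$ of which are linearly independent. Put
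$$
F=\{c_1x,\dots,c_sx\}\subseteq X,
$$
and let $a\in H_F$. Since $c_i\in H_{F_0}$ and $ac_ix\in X$, we have
\begin{equation}\label{e:extreme}
h_b(c_i)\leq\rho\qquad\hbox{and}\qquad h_b(ac_ix)\leq h_b(x)\qquad\hbox{for all }i.
\end{equation}
It suffices to show that $h_b(a)\leq C(\rho+1)$.

Fix a place $v$, and write $\beta=b_v$ and $\|\cdot\|=\|\cdot\|_\beta$. Let $\nu_v=N$ if $v$ is archimedean, and $\nu_v=1$ otherwise. For $N\times N$ matrices $u_1,\dots,u_{N^2}$, let $\Delta(u_1,\dots,u_{N^2})$ be the determinant of their coordinates in the basis of matrix units. We claim that
\begin{equation}\label{e:hadamard}
|\Delta(u_1,\dots,u_{N^2})|_v\leq\nu_v^{N^2/2}\,\|u_1\|\cdots\|u_{N^2}\|.
\end{equation}
Conjugation has determinant $1$ on the matrix algebra, so we may compute in any basis $e_1,\dots,e_N$. In the archimedean case, take an orthonormal basis and use Hadamard's inequality. In the other case, take an orthogonal basis. The $(i,i')$-entry of $u$ then has absolute value at most $\|u\|\beta(e_{i'})/\beta(e_i)$, and the product of all $N^2$ ratios is $1$. This proves~\eqref{e:hadamard}.

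For $I\subseteq\{1,\dots,s\}$ of size $N^2$, let $\Delta_I\in L^\ast$ be the value of $\Delta$ on the $c_i$ with $i\in I$. Define
$$
\gamma_{I,v}=\log\frac{\nu_v^{N^2}\prod_{i\in I}\|c_i\|}{|\Delta_I|_v},\qquad\gamma_v=\sum_I\gamma_{I,v}.
$$
By~\eqref{e:hadamard}, each $\gamma_{I,v}$ is non-negative. By~\eqref{e:extreme} and the product formula,
\begin{equation}\label{e:gamma}
\sum_vw_v\gamma_v\leq\binom{s}{N^2}N^2(\log N+\rho).
\end{equation}

Next, there is a non-zero matrix $u$ with $\|aux\|\geq\|a\|\,\|u\|\,\|x\|$. Indeed, choose non-zero vectors $y$ and $z$ at which $x$ and $a$, respectively, attain their norms. Choose a linear form $\phi$ of norm $1/\beta(xy)$ with $\phi(xy)=1$: an orthogonal projection gives one in the archimedean case, and a coordinate in an orthogonal basis gives one otherwise. Then $u:\xi\mapsto\phi(\xi)z$ has the required property.

Write $u=\sum_{i\in I}t_ic_i$. By Cramer's rule,~\eqref{e:hadamard} and the inequalities $\|c_i\|\geq1$,
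$$
|t_i|_v\leq\nu_v^{N^2/2}\,\|u\|\,|\Delta_I|_v^{-1}\prod_{i'\in I}\|c_{i'}\|.
$$
Also $\|aux\|\leq\nu_v^2\max_{i\in I}|t_i|_v\|ac_ix\|$, and $N^2/2+2\leq N^2$. Hence some $i\in I$ satisfies
\begin{equation}\label{e:good}
\log\|ac_ix\|\geq\log\|x\|+\log\|a\|-\gamma_v.
\end{equation}
As $I$ was arbitrary,~\eqref{e:good} fails for at most $N^2-1$ indices $i$. For those indices we use $x=c_i^{-1}a^{-1}(ac_ix)$ and~\eqref{e:norms} to get
$$
\log\|ac_ix\|\geq\log\|x\|-(N-1)\bigl(\log\|a\|+\log\|c_i\|\bigr).
$$
Since $s-N(N^2-1)\geq1$, adding these $s$ inequalities gives
$$
\sum_{i=1}^s\log\|ac_ix\|\geq s\log\|x\|+\log\|a\|-s\gamma_v-N\sum_{i=1}^s\log\|c_i\|.
$$
Finally, multiply by $w_v$ and sum over $v$. By~\eqref{e:extreme}, the left-hand side becomes at most $sh_b(x)$. Therefore
$$
h_b(a)\leq s\sum_vw_v\gamma_v+Ns\rho,
$$
and the result follows from~\eqref{e:gamma}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:rich}]
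Choose $J$, depending only on $N$, such that
$$
\frac{\sqrt J}{12N}>C\Bigl(1+\frac{2N}{\varepsilon}\Bigr).
$$
Put $j=2^Js$ and $\kappa=j+1$. Suppose that $H_F$ is rich for every non-empty $F\subseteq X$ of size at most $\kappa$. Then $r_j\geq\varepsilon/(2N)>0$ by Lemma~\ref{l:gap}. Lemmas~\ref{l:decay} and~\ref{l:nodecay} now give
$$
\frac{\sqrt J}{12N}\,r_j\leq r_s\leq C(r_j+1)\leq C\Bigl(1+\frac{2N}{\varepsilon}\Bigr)r_j,
$$
contrary to the choice of $J$.
\end{proof}

\section{Confining the copies of a bounded subset}\label{s:pin}

In this section we prove Theorem~\ref{t:pin}. Proposition~\ref{p:rich} will rule out semisimple groups, and the following lemma will rule out unipotent radicals. We regard $\Qb$ as a subfield of $\mathbb{C}$.

\begin{lemma}\label{l:line}
Every non-empty finite subset $X$ of the group $\AGL_1(\Qb)$ has a non-empty subset $F$ of size at most $5$ such that the elements of $H_F(X)$ have a common fixed point in $\Qb$.
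\end{lemma}

\begin{proof}
The elements of $X$ are maps $z\mapsto\alpha z+\alpha'$. Put into $F$ one element for which $|\alpha|$ is least and one for which it is greatest. Then every element of $H_F(X)$ is an isometry of the plane $\mathbb{C}$.

Let $D$ be the smallest closed disc containing $\{x(0)\mid x\in X\}$. There are at most three of these points for which $D$ is again the unique smallest disc containing them, and we add corresponding elements of $X$ to $F$. If $g\in H_F(X)$, then $g^{-1}D$ contains these points and has the same radius as $D$. So $g^{-1}D=D$, and $g$ fixes the centre of $D$. This centre is algebraic, since it is one of the points, the midpoint of two of them, or the circumcentre of three.
\end{proof}

We use an ultraproduct to keep track of degrees of varieties, as is done for approximate groups in~\cite{BGT}. For the facts about algebraic groups, see~\cite{Borel}.

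\begin{proof}[Proof of Theorem~\ref{t:pin}]
Suppose that the theorem is false for $n$. For each positive integer $j$, choose a set $X_j$ showing that $m(n)=j$ does not work. Fix a non-principal ultrafilter. Let $\mathbb{F}$ be the corresponding ultrapower of $\Qb$, an algebraically closed field of characteristic zero, and let $X\subseteq\GL_n(\mathbb{F})$ be the ultraproduct of the $X_j$. Below, $F$ always denotes a non-empty finite subset of $X$, and $H_F=H_F(X)$.

The Zariski topology is Noetherian, so we may choose $F_0$ such that the closure $Z$ of $H_{F_0}$ in $\GL_n(\mathbb{F})$ is minimal. Then
\begin{equation}\label{e:dense}
H_F\hbox{ is dense in }Z\hbox{ whenever }F\supseteq F_0.
\end{equation}
We claim that $Z$ is a group. Let $g\in H_{F_0}$ and put $F=F_0\cup gF_0$. Then $H_Fg\subseteq H_{F_0}$, so $Zg\subseteq Z$ by~\eqref{e:dense}. As $H_{F_0}$ is dense in $Z$, it follows that $ZZ\subseteq Z$. Also $1\in Z$. A closed submonoid of an algebraic group is a subgroup, and the claim follows. Let $Z^\circ$ be the identity component of $Z$.

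Put $X'=H_{F_0}\cap Z^\circ$, and let $E$ be a non-empty finite subset of $X'$. Take $F=F_0\cup EF_0$. Every $g\in H_F\cap Z^\circ$ satisfies $gE\subseteq X'$, and $H_F\cap Z^\circ$ is dense in $Z^\circ$ by~\eqref{e:dense}. Hence, if $\pi:Z^\circ\to\GL_N(\mathbb{F})$ is a homomorphism of algebraic groups and $Y=\pi(X')$, then
\begin{equation}\label{e:quotient}
H_E(Y)\hbox{ contains a dense subset of }\pi(Z^\circ)\hbox{ for every non-empty finite }E\subseteq Y.
\end{equation}
Both $Z^\circ$ and $\pi$ are given by finitely many polynomials, and $H_{F_0}$ is an ultraproduct of finite sets. So $Y$ is also an ultraproduct of finite sets. There are now three cases.

\smallskip
\noindent\emph{Case 1: $Z^\circ$ is not solvable.}
Then $Z^\circ$ has a simple quotient. Let $\pi$ be given by the adjoint representation of this quotient, so that $G=\pi(Z^\circ)$ is a connected simple subgroup of $\SL_N(\mathbb{F})$ acting irreducibly, with $N\geq3$. By Proposition~\ref{p:rich} and \L o\'s's theorem, there is a non-empty $E\subseteq Y$ of size at most $\kappa(N)$ such that $H_E(Y)$ is not rich. We contradict~\eqref{e:quotient} by showing that every dense subset $H$ of $G$ is rich.

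By Burnside's theorem, $G$ spans the matrix algebra. As $G$ is an irreducible variety, $H$ is not covered by finitely many proper linear subspaces. We can therefore choose the matrices required in (R1) one at a time.

Suppose that (R2) fails. Then $\tr[g^M,g'^M]=N$ holds identically on $G\times G$. In characteristic zero the $M$th power map on $G$ is dominant, so every commutator in $G$ has trace $N$. However, there is a non-trivial algebraic homomorphism $\SL_2(\mathbb{F})\to G$, and each matrix $\mathrm{diag}(t,t^{-1})$ is a commutator in $\SL_2(\mathbb{F})$. The image of this matrix has trace $t^{k_1}+\dots+t^{k_N}$, for integers $k_i$ that are not all zero, and this is not constant in $t$. So (R2) holds, and Case~1 does not occur.

\smallskip
\noindent\emph{Case 2: $Z^\circ$ is solvable but is not a torus.}
Write $Z^\circ=U\rtimes T$, with $U\neq1$ unipotent and $T$ a torus. The group $U/[U,U]$ is a non-zero vector space on which $T$ acts diagonalizably, so it has a one-dimensional $T$-equivariant quotient. This gives a homomorphism $\pi:Z^\circ\to\AGL_1(\mathbb{F})\leq\GL_2(\mathbb{F})$ whose image contains all translations. By Lemma~\ref{l:line} and \L o\'s's theorem, there is a non-empty finite $E\subseteq Y$ such that $H_E(Y)$ fixes a point of $\mathbb{F}$. By~\eqref{e:quotient}, this point is fixed by all translations, which is absurd.

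\smallskip
\noindent\emph{Case 3: $Z^\circ$ is a torus.}
Let $D$ be the group of diagonal matrices, and choose $p\in\GL_n(\mathbb{F})$ with $Z^\circ\leq p^{-1}Dp$. Then $Z\cap p^{-1}Dp$ has finite index, say $m_0$, in $Z$. Fix finitely many polynomials defining $Z$. Consider the assertion that their zero set in $\GL_n$ is a subgroup, that it contains $H_{F_0}(X)$, and that it is covered by $m_0$ cosets of its intersection with $p^{-1}Dp$. This is a first-order statement about $X$ and finitely many parameters. By \L o\'s's theorem, the corresponding statement holds for $X_j$ for infinitely many $j$. Taking $j\geq\max\{m_0,|F_0|\}$ contradicts the choice of $X_j$.
\end{proof}

\section{Proving Theorems~\ref{t:affine} and~\ref{t:linear}}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{t:linear}]
Put $m=m(n)$ and $R=18m(m+1)(n+2)$. Suppose first that $\Gamma=\GL_n(\Qb)$, and let $f\sim_Rf'$. Apply Theorem~\ref{t:pin} to $\supp f$. We obtain a frame $P$ of at most $m$ points of $\supp f$ and a subgroup $Z$ containing $H_P(\supp f)$. By Proposition~\ref{p:toral}, $\rn(Z)\leq18m(n+2)$. So $f$ and $f'$ are equivalent by Lemma~\ref{l:frame}.

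Now let $\Gamma\leq\GL_n(K)$ be arbitrary, let $f\sim_Rf'$, and put $S=\supp f\cup\supp f'$. Choose a finitely generated $\mathbb{Q}$-subalgebra $A$ of $K$ containing the entries of the matrices in $S\cup S^{-1}$. We also require $A$ to contain, for each pair of distinct elements of $S^{-1}S$, the inverse of a non-zero entry of their difference. By the Nullstellensatz there is a $\mathbb{Q}$-algebra homomorphism $A\to\Qb$. It induces a group homomorphism $\sigma:\langle S\rangle\to\GL_n(\Qb)$ that is injective on $S^{-1}S$, and hence on $S$.

In a regular action, tuples $(x_i)$ and $(y_i)$ lie in the same orbit if and only if $x_1^{-1}x_i=y_1^{-1}y_i$ for all $i$. Thus two tuples with entries in $S$ lie in the same $\Gamma$-orbit if and only if their images lie in the same $\GL_n(\Qb)$-orbit. It follows that the images of $f$ and $f'$ have the same $R$-deck, so they are equivalent by the first paragraph. We can therefore list $\supp f$ as $(x_i)$ and $\supp f'$ as $(y_i)$ in such a way that $f(x_i)=f'(y_i)$ and the tuples $(\sigma x_i)$ and $(\sigma y_i)$ lie in the same orbit. Then $(x_i)$ and $(y_i)$ lie in the same $\Gamma$-orbit, and $f$ is equivalent to $f'$.
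\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:affine}]
Put $R=R(d+1)$ and $k=(d+2)R+d+1$, and let $f$ and $f'$ be multisets on $K^d$ with $f\sim_kf'$. Let $\Pi$ be the affine span of $\supp f$, and let $P$ be a tuple of $\dim\Pi+1$ affinely independent points of $\supp f$. Since $D_{f'}(P)>0$, we may assume that the points of $P$ also lie in $\supp f'$. If $\supp f'$ were not contained in $\Pi$, it would contain $\dim\Pi+2$ affinely independent points, and no copy of these lies in $\supp f$. So both multisets are supported in $\Pi$.

Let $\Gamma$ be the group induced on $\Pi$ by its setwise stabilizer in $G$, and write $D^\Gamma$ for decks with respect to $\Gamma$. If a tuple in $\Pi$ spans $\Pi$, then every element of $G$ mapping it into $\Pi$ stabilizes $\Pi$. For such tuples, $D^\Gamma$ and $D$ agree on $f$ and on $f'$. In particular, $D^\Gamma_f(P)=D^\Gamma_{f'}(P)>0$.

Let $I$ be any tuple in $\Pi$ of length at most $(d+2)R$. The set $\Gamma I\times\Gamma P$ is a union of $\Gamma$-orbits of spanning tuples of length at most $k$, and summing over it gives
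$$
D^\Gamma_f(I)\,D^\Gamma_f(P)=D^\Gamma_{f'}(I)\,D^\Gamma_{f'}(P).
$$
Hence $f\sim_{(d+2)R}f'$ for the action of $\Gamma$ on $\Pi$.

Now $P$ is a frame for $\Gamma$ with at most $d+1$ points. The group $\Gamma$ embeds in $\GL_{d+1}(K)$, so $\rn(\Gamma)\leq R$ by Theorem~\ref{t:linear}. Lemma~\ref{l:frame}, with $Z=\Gamma$, shows that $f$ and $f'$ are equivalent under $\Gamma$, and hence under $G$.
\end{proof}

\section{Some affine groups having large reconstruction number}\label{s:examples}

The lower bounds in~\cite{dVGS} come from pairs of configurations that become equivalent when any one entry is deleted. Such pairs also have equal decks.

\begin{lemma}\label{l:delete}
Let $X=X_0\sqcup\dots\sqcup X_r$ and $X'=X'_0\sqcup\dots\sqcup X'_r$ be finite subsets of $\Omega$. Suppose that for each $i$ there is $g_i\in G$ with $g_iX_j=X'_j$ for all $j\neq i$. Then $X\sim_rX'$.
\end{lemma}

\begin{proof}
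Given a tuple of at most $r$ points of $X$, let $i$ be the least index such that the tuple misses $X_i$, and apply $g_i$. For each length, this is an orbit-preserving bijection onto the tuples of points of $X'$.
\end{proof}

Examples like the two below are well known; for elementary abelian groups, see~\cite{Pebody}. We arrange them to match the two constructions of~\cite{dVGS}. The first uses a subgroup of index $2$ in a group generated by reflections, and the second uses a frame together with one dependent element.

\begin{proposition}\label{p:examples}
\leavevmode
\begin{enumerate}
\item If $d\geq2$ and $G$ is the group of orientation-preserving isometries of $\mathbb{R}^d$, then $\rn(G,\mathbb{R}^d)\geq d+1$.
\item If $K$ is an infinite field of characteristic $p>0$ and $G$ is the group of translations of $K$, then $\rn(G,K)=\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), let $X=\{x_0,\dots,x_d\}$ be the vertex set of a $d$-simplex with distinct edge lengths, and let $X'=\tau X$ for a reflection $\tau$. Let $\tau_i$ be the reflection in the hyperplane through the $x_j$ with $j\neq i$. The elements $g_i=\tau\tau_i$ lie in $G$, so $X\sim_dX'$ by Lemma~\ref{l:delete}. The only isometry mapping $X$ to $X'$ is $\tau$, which is not in $G$.

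For (2), let $r\geq2$, and let $A$ be an additive subgroup of $K$ with $\mathbb{F}_p$-basis $e_1,\dots,e_r$ and coordinates $\xi_1,\dots,\xi_r$. For $1\leq i\leq r$, let $W_i=W'_i$ be the hyperplane $\xi_i=0$ of $A$. Let $W_0$ and $W'_0$ be the hyperplanes $\sum_i\xi_i=0$ and $\sum_i\xi_i=1$. Choose $z_0,\dots,z_r$ in distinct cosets of $A$, and put $X_i=z_i+W_i$ and $X'_i=z_i+W'_i$. Lemma~\ref{l:delete} applies, with $g_0$ the identity and $g_i$ the translation by $e_i$. So the unions $X$ and $X'$ satisfy $X\sim_rX'$.

Suppose that $X+t=X'$. Translation permutes the cosets of $A$, and no two of the $W_i$ are parallel, so $X_i+t=X'_i$ for every $i$. Then $t\in W_1\cap\dots\cap W_r=\{0\}$, contradicting $X_0\neq X'_0$. Thus $\rn(G,K)>r$ for every $r$.
\end{proof}

\end{document}
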